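# Heegaard genus and the depth of taut foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in a hyperbolic 3-manifold of Heegaard genus $g$, a norm-minimizing surface meeting every cusp is a union of leaves of a taut foliation of depth at most $Cg^2$, where $C$ is a universal constant. In particular, tunnel number bounds the depth of a hyperbolic knot with unique minimal genus Seifert surface or non-trivial Alexander polynomial.

## §0 Introduction

Thurston [Th] proved that compact leaves of taut foliations minimize the Thurston norm. Gabai [Ga1] proved the converse, using foliations of finite depth. Here a compact leaf has depth 0, and a leaf has depth at most $n$ if it limits only on leaves of depth less than $n$. The depth of a foliation is the largest depth of a leaf. The *depth* of a knot is the least depth of a taut foliation of its exterior whose only compact leaf is a Seifert surface.

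How much depth is needed? Cantwell and Conlon [CC] showed that iterated Whitehead doubles have arbitrarily large depth, and asked what happens for hyperbolic knots. Kobayashi [Ko] found a hyperbolic knot of depth two. Brittenham [Br] found infinitely many of depth at least two, all of tunnel number two and with unique minimal genus Seifert surface, but obtained no upper bound on their depths.

Upper bounds have since come from Floer homology. For sutured manifolds with $H_2=0$, Juhász [Ju] bounded the length of a hierarchy, and Li [Li] the depth of a foliation, in terms of the rank of sutured Floer homology. This rank is unbounded even for twist knots.

Here we show that the Heegaard genus alone bounds the depth. Let $M$ be a compact, connected, oriented 3-manifold of Heegaard genus $g$, whose interior is hyperbolic of finite volume. Call a non-empty norm-minimizing surface $S\subset M$ *admissible* if its components have negative Euler characteristic and it meets every boundary torus, in coherently oriented essential curves. We prove that **every admissible surface is a union of leaves of a taut foliation of depth at most $Cg^2$** (Theorem 10). For a knot with unique minimal genus Seifert surface, or with non-trivial Alexander polynomial, $S$ can be made the only compact leaf (Corollary 11).

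Our approach is to decompose along a surface in a generic homology class, discard the product regions, and repeat. This gives a tower of sutured manifolds, each homologically trivial in the one before (Section 1). Each floor of the tower costs a bounded amount of depth (Section 2). After $O(g^2)$ floors no essential curve on a Heegaard surface survives (Section 3). What remains is a union of handlebodies with controlled meridian disks, and these disappear after $O(g^2)$ further floors (Section 4).

Several ideas are borrowed. That a generic class leaves homologically trivial guts goes back to Agol [Ag], and Lemma 1 is a version of results of Agol and Zhang [AZ]. Parallelity bundles are used as in Lackenby [La]. Section 2 performs simultaneously a kind of modification that Li [Li] performs one annulus at a time. The closest precedents for Section 3 are the bounds, in terms of Heegaard genus, on the number of JSJ pieces [SS] and on the number of disjoint incompressible surfaces of bounded genus [ES]. Our surfaces have unbounded genus, and homological triviality takes the place of a genus bound.

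## §1 The construction

Fix $M$ and an admissible surface $S$. The constants written $C$, or implied by $O(\cdot)$, are universal.

A sutured manifold $N$ carries a family of curves $\gamma$ dividing $\partial N$ into $R_+$ and $R_-$. We write $R=\partial N\setminus\gamma$. It is *taut* if it is irreducible and $R_\pm$ are incompressible, norm-minimizing and without spheres. A *decomposing surface* $\Sigma$ is oriented and properly embedded, with $\partial\Sigma$ transverse to $\gamma$, and no curve of $\partial\Sigma$ bounds a disk in $R$. Cutting along it, and adding its two sides to $R_+$ and $R_-$, gives a sutured manifold $N|\Sigma$. We call $\Sigma$ *taut* if $N|\Sigma$ is; then $\Sigma$ is incompressible. A *product disk* meets $\gamma$ twice, and a *product annulus* runs from $R_+$ to $R_-$.

**Theorem** [Ga1, Lemma 3.12], [Ga2, Lemma 0.7]**:** *The result of decomposing $N$ along a product disk or an incompressible product annulus is taut if and only if $N$ is. If $N$ is taut, every non-zero class in $H^1(N;\mathbb Z)$ is dual to a taut decomposing surface.*

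We regard $M$ as sutured, with $R_+=\partial M$, so that $M|S$ is taut. All other compact sutured manifolds below are taut, $\pi_1$-injective submanifolds of $M|S$. Since $S$ meets every cusp, their groups contain no $\mathbb Z^2$. So $R$ contains no tori, and the boundary of a component never lies entirely in $R_+$ or in $R_-$.

A *core* of $N$ is a sutured manifold $G$ with no product components such that $N=G\cup(P\times I)$ for some surface $P$. The gluing is along annular neighborhoods of all the sutures of $G$. We require these annuli to be incompressible, and call them *gates*. Cutting along product disks and incompressible product annuli, and discarding product components, gives a core. A core of a core is a core, and a core of $N$ is empty exactly when $N$ is a product.

A *horizontal surface* is a taut decomposing surface, with boundary parallel to $\gamma$, which splits $N$ into an upper part adjacent to $R_+$ and a lower part adjacent to $R_-$. A connected non-product $N$ is *prime* if one of these parts is always a product. By Haken finiteness, applied to the double along the sutures, repeatedly splitting non-prime, non-product components ends with products and prime manifolds. We call the union of the surfaces used a *horizontal family*.

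Finally, $G$ is *lean* if it is connected, is neither a product nor a solid torus, and has two further properties:

- every product disk is $\partial$-parallel;
- every incompressible annulus with boundary in $R$ is parallel to an annulus in $\partial G$ containing at most one suture.

**Lemma 1.** *Suppose that $N$ is prime and has no solid torus core. Then the same holds for every core of $N$. Every incompressible annulus with both ends in $R_+$, or both in $R_-$, is parallel into $R$. Moreover $N$ has a lean core.*

**Proof:** If a core were a disjoint union $G_1\sqcup G_2$, the horizontal surface $R_-(G_1)\cup(P\times\frac12)\cup R_+(G_2)$ would contradict primeness. A horizontal surface in a core extends across $P\times\frac12$. This gives the first claim.

Suppose that $A$ is an incompressible annulus with ends in $R_+$, not parallel into $R_+$. Let $T$ be a neighborhood of $R_+\cup A$. A torus in the frontier of $T$ is compressible and contains an essential loop, so it bounds a solid torus, which we add to $T$. The remaining frontier has no spheres, disks or tori, and has the homology class and Euler characteristic of $R_+$. It is therefore horizontal. The manifold $T$ is not a product, because it contains $A$, and it is a product outside a solid torus around $A$. The other part of $N$ must then be a product, so this solid torus is a core of $N$, a contradiction.

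Now choose a core which minimizes first $-\chi(R_+)$, and then the largest number of disjoint, non-parallel, non-peripheral essential curves in $R_+$. Cutting along a product disk that is not $\partial$-parallel would lower this complexity. So would cutting along an incompressible product annulus with non-peripheral end in $R_+$. If that end is peripheral, slide it across the suture and apply the second claim. Hence this core is lean. ∎

We next measure how a sutured manifold sits in $M$. A *frame* for $N$ is a graph $\Lambda$, with regular neighborhood $U$, such that $\gamma\subset\partial U$ and $N$ is obtained from $U$ by attaching 2-handles along annuli disjoint from $\gamma$. When $N=M$ we allow 3-handles as well.

Each edge $e$ has a meridian disk $D_e$, which meets the attaching annuli in spanning arcs. The ends of these arcs and the points of $\gamma$ make $D_e$ a polygon, with *attaching* sides and *free* sides. The *weight* of $e$ is one more than the number of vertices of $D_e$. Given a Morse function $f$ on $M$, the frame has *width* at most $w$ if, after an isotopy putting $\Lambda$ in Morse position, every regular level meets $\Lambda$ in total weight at most $w$.

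**Lemma 2.** *(1) There is a Morse function $f$, constant on boundary components and with $O(g)$ critical points, for which $M$ has a frame of width $O(g)$.*

*(2) Let $\Lambda$ have width $w$, and let $\Lambda'\subset U$ be a weighted graph. Suppose that along each edge $e$ it consists of parallel strands of total weight $O(\mathrm{weight}(e))$, and that in each vertex ball it is obtained by pushing in disjoint trees from the boundary sphere. Then $\Lambda'$ has width $O(w)$. In particular, if the sutures are essential, they can be isotoped to meet each level in $O(w)$ points.*

**Proof:** (1) Triangulate the two compression bodies of a genus $g$ splitting with $O(g)$ tetrahedra, so that the two triangulations of the splitting surface $T$ have equally many vertices. These are joined, up to isotopy, by some number $m$ of flips. Insert $T\times[0,m]$ between the compression bodies. Divide each $T\times[j,j+1]$ into prisms, one over the flipped quadrilateral and one over each other triangle.

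The dual graph of this cell structure is a frame with bounded weights. Let $f$ be the projection on $T\times[0,m]$, extended over the compression bodies by smoothing a generic simplexwise linear function on a bounded subdivision. Then $f$ has $O(g)$ critical points, and after a perturbation each level meets the graph $O(g)$ times.

(2) Shrink each vertex ball toward its vertex. The strands leaving it have total weight $O(w)$. Bend them so that they all leave from the top, which at most triples the count. The forest inside is then isotopic to a braid sitting on trees with one minimum each. ∎

We fix this function $f$ from now on.

**Proposition 3.** *Let $N$ be $M$ or a lean sutured manifold, with a frame of width $w$. Let $\psi\in H^1(N;\mathbb Z)$, with $\psi$ dual to $S$ if $N=M$. There are a taut decomposing surface $\Sigma$ dual to $\psi$ (isotopic to $S$ if $N=M$), a horizontal family $H$ in $N|\Sigma$, and a core of $(N|\Sigma)|H$, each of whose components is either a solid torus or a lean manifold with a frame of width at most $Cw$.*

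*If $N\ne M$, then $\psi$ can be chosen so that $H_1(G;\mathbb Q)\to H_1(N;\mathbb Q)$ is zero for each of these lean components $G$.*

**Proof:** *Choice of surface.* Among the surfaces allowed, with boundary disjoint from the 2-handles, choose $\Sigma$ to meet the curves $\partial D_e$ least often.

Suppose that two consecutive points of $\partial\Sigma$, on a free side in $R_+$, face each other with their $R_+$ sides. Add to $\Sigma$ a band parallel to the segment between them. If a new boundary curve bounds a disk in $R_+$, add that disk as well. Either this is an isotopy, or the old $N|\Sigma$ is obtained from the new one by decomposing along a product disk or an incompressible product annulus. (When $N=M$ it is an isotopy.) So the new surface is taut, contradicting minimality. The same holds in $R_-$. Thus the coorientation of $\partial\Sigma$ changes at most once along each free side.

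Choose a horizontal family $H$ in $N|\Sigma$. Its boundary can be put in $\partial N$, running coherently parallel to $\partial\Sigma$ and $\gamma$. Then $\Sigma'=\Sigma\cup H$ is a taut decomposing surface in $N$, with at most three changes of coorientation on each free side. Subdivide the sides at these changes.

*Normal form.* Isotope $\Sigma'$ rel boundary to miss the 3-handles and to meet the 2-handles in as few horizontal disks as possible. Subject to this, minimize its intersection with the $D_e$. By the usual innermost disk and outermost arc arguments, it meets the vertex balls in disks and each $D_e$ in arcs, none of which returns to the same attaching side. An arc returning to a free side would force a change of coorientation there. So every arc joins distinct sides. It follows that, apart from rectangles between parallel arcs, the pieces of $D_e$ have $O(\mathrm{weight}(e))$ sides in total.

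Let $B\subset N|\Sigma'$ be the union of the thickened rectangles and the slices of the 2-handles. It is an $I$-bundle. The remaining pieces of $U$ form a neighborhood $U'$ of a graph $\Lambda'$, with one vertex for each piece of a vertex ball and one edge for each non-rectangular piece of a $D_e$. Weighted by numbers of sides, $\Lambda'$ satisfies the hypotheses of Lemma 2(2).

If $N=M$, the slices adjacent to 3-handles are components of $B$, and we cancel all the 3-handles against such slices. So in every case $N|\Sigma'=U'\cup B$. The frontier of $B$ consists of vertical squares and vertical annuli.

*Pruning.* A compressible annulus with boundary in $R$ has ends bounding disks in $R$. If these disks are disjoint, the annulus cuts off a 2-handle. If they are nested, it cuts off a cube with a possibly knotted hole, whose deletion changes the manifold only by an isotopy. So does the deletion of the ball or solid torus cut off by a $\partial$-parallel disk or annulus. Call all these regions *small sides*.

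Suppose we are given disjoint disks and annuli, each with a small side. Their dual graph is a tree. Directing its edges away from the small sides, we find a sink, that is, a piece whose complement is a disjoint union of small sides. To *prune* is to delete those small sides which are not 2-handles.

Now consider a prime component of $N|\Sigma'$ with no solid torus core. The frontier squares of $B$ are product disks, because a rectangle touching a free side lies between coherently cooriented arcs. Cut along these squares, and along those frontier annuli which are incompressible product annuli. By Lemma 1 just one non-product component $N''$ results, and every frontier annulus left in it has a small side.

If the sink were a component of $B$, then $N''$ would be a product, or would have its whole boundary in $R_+$ or $R_-$. So the sink is a component of $U'$. Pruning makes a component of $\Lambda'$ a frame for $N''$. The new sutures cross each former attaching side at most once, so this frame has width $O(w)$.

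*Passing to a lean core.* Let $G$ be a lean core of $N''$. Put its gates in normal form with respect to the frame of $N''$, this time allowing their boundaries to move in $R$. No arc returns to the same free side, since an outermost one could be removed using the incompressibility of $R$. As before we get $G=U'\cup B$.

Draw each suture of $G$ along the $R_+$ edge of its gate. The frontier annuli then have boundary in $R(G)$. A frontier square meets the sutures at most four times. If it meets them four times, both of its arcs in the gates are inessential, and it can be isotoped off the sutures. Since $G$ is lean, every frontier component has a small side.

The sink is not in $B$, since the horizontal boundary of $B$ lies in annuli and disks, and $G$ is not a ball or a solid torus. Prune, redrawing on each frontier component the one suture, or at most two arcs of sutures, deleted with its small side. This gives a frame for $G$ of width $O(w)$.

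*Choice of $\psi$.* The number of edges in the frame of $N''$ is bounded by a number $b$ which depends on the frame of $N$, but not on $\psi$. So the image of $H_1(N'')$ in $H_1(N)$ is generated by closed edge paths of length at most $b$ in $\Lambda$. These represent finitely many rational classes. Choose $\psi$ to be non-zero on each non-zero one. Since $N''$ misses $\Sigma$, the class $\psi$ vanishes on it. So the image of $H_1(N'';\mathbb Q)$ is zero, and with it the image of $H_1(G;\mathbb Q)$. ∎

We can now build the *tower* $\mathcal G_0\supset\mathcal G_1\supset\cdots$. Let $\mathcal G_0$ be the core given by Proposition 3 for $N=M$. To get $\mathcal G_{i+1}$, apply Proposition 3 to each lean component of $\mathcal G_i$, with $\psi$ as in its last sentence, and take the union of the resulting cores. Each solid torus component is decomposed along a meridian disk meeting the sutures minimally, which leaves a product.

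For use in Corollary 11 we make one exception. In passing from $\mathcal G_0$ to $\mathcal G_1$, the classes may be arbitrary. On a solid torus this means using several parallel disks, or none.

The lean components of $\mathcal G_i$ have frames of width $O(C^{i+1}g)$. The *height* of the tower is the least $r$ for which $\mathcal G_r$ is empty.

## §2 From height to depth

We now turn the tower into a foliation. The difficulty is that a cohomology class on a core need not extend over the product regions attached to it. We repair all of these regions at once.

**Proposition 4.** *If the tower has height $r$, then $S$ is a union of leaves of a cooriented taut foliation of $M$, transverse to $\partial M$, of depth at most $5r+2$.*

**Proof:** We begin with $S$ and add leaves in stages. At each stage the completed complement of the leaves has the form $\mathcal N=G\cup(P\times I)$, where $G$ is a compact core and $P$ need not be compact.

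Let $\Sigma$ be a taut decomposing surface in $G$, possibly empty. Let $\lambda$ be a properly embedded cooriented 1-manifold in $P$ which matches $\Sigma$ along the gates. To *spin* $\Sigma\cup(\lambda\times I)$ is to form its oriented sum $L$ with two sequences of parallel copies of $R_+(\mathcal N)$ and $R_-(\mathcal N)$, converging to these surfaces.

The surface $L$ limits only on $R(\mathcal N)$. In $P\times I$, and in a collar of $R(\mathcal N)$, it is transverse to the $I$-fibers and covers the base. Its complement consists of $G|\Sigma$ with products attached along the sutures. So we may add $L$ to our leaves and continue.

Call a component of $P$ *open* if it is non-compact or has boundary other than gates. We claim that three spins with $\Sigma$ empty make every component adjacent to a gate open.

Call a component of $P$ or of $R_\pm(G)$ *rich* if it is open or has positive genus. Among components adjacent to gates, one which is not rich has at least two gates. Each gate adjoins one component of $P$ and one of $R_+(G)$. By Hall's marriage theorem, we can therefore assign to each non-rich component of $P$ or $R_+(G)$ one of its gates, its *exit*, so that no gate is used twice.

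Spinning along annuli parallel to the gates realizes any integer offsets $o(s)$ at the gates $s$, in the following sense. The new base surface contains copies $(Q,m)$, $m\in\mathbb Z$, of each component $Q$ of $P$. At a gate $s$, the copy $(Q,m)$ is attached:

- to $G$, if $m+o(s)=0$;
- to copy number $m+o(s)$ of $R_+(G)$, if this number is positive;
- to the corresponding copy of $R_-(G)$, if it is negative.

For the first spin put $o(s)=1$ at the exits of components of $P$, and $o(s)=0$ elsewhere. Start from $G$ at a gate with offset 0, and leave each piece through its exit. The copy numbers increase, so we either reach a rich piece or visit infinitely many pieces. The new component at this gate is therefore rich. In particular, every component of $R_+(G)$ with boundary is now rich or adjacent to a rich component of $P$.

For the second spin choose exits afresh, using $R_-(G)$ in place of $R_+(G)$. Put $o(s)=-1$ at the exits of components of $P$, and $o(s)=0$ elsewhere. Gates with offset 0 lead to rich components, as before. A gate with offset $-1$ is attached to some $(Q,1)$. Through another gate, this piece is attached to a copy of a component of $R_+(G)$, which is rich or adjacent to a rich piece. So every gate now leads to a rich component.

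For the third spin let $\lambda$ consist of one non-separating curve in each of these components which is not open. This replaces them by infinite cyclic covers, and proves the claim.

Any $\Sigma\subset G$ now extends over $P\times I$: run disjoint arcs of $\lambda$ from the gates to infinity or to the remaining boundary. A fourth spin along $\Sigma$ and a fifth along $H$ take us from $\mathcal G_i$ to $\mathcal G_{i+1}$. One initial spin takes us from $M|S$ to $\mathcal G_0$. After $5r+1$ spins only products remain, and we foliate them as products.

The result is a topological foliation. Indeed, one spin after a leaf appears, each of its points has a fibered neighborhood $D^2\times I$ which misses all later cores and has top and bottom in leaves. All later leaves cross it in graphs over $D^2$. The leaves can be made smooth by [Ca]. Each leaf limits only on leaves from earlier stages, so the depth is at most $5r+2$.

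It remains to check tautness. At every stage $R(\mathcal N)$ is incompressible in $\mathcal N$, so by induction all leaves are $\pi_1$-injective. A leaf meeting no closed transversal is a torus or an annulus [Go]. There is no such torus, since the groups of $M|S$ contain no $\mathbb Z^2$. An annulus would be $\partial$-parallel, and so would have oppositely cooriented boundary curves. But all leaves cross the $I$-fibers of $\partial M\setminus\partial S$ positively. ∎

## §3 Curves of small tunnel number

In this section we show that an essential knot lying far down the tower has an exterior of large Heegaard genus. Our first tool is a form of Scharlemann's parameterizing surface argument [Scha].

The *index* of a surface $Q$ in a sutured manifold is $|\partial Q\cap\gamma|-2\chi(Q)$. It is unchanged by decomposition, since each arc of $Q\cap\Sigma$ adds one to $\chi$ and adds two points on the sutures. A *trivial disk* is a disk with boundary in $R$.

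Let $\Sigma$ be a taut decomposing surface in $N$. We consider two kinds of surface $Q$. The first is a disjoint union of properly embedded, non-trivial disks. For the second, let $Z$ be a compact connected submanifold of the interior of $N|\Sigma$ containing a loop essential in $M$. Then $Q\subset N\setminus\operatorname{int}Z$ is a compressing disk for $\partial Z$, or a $\pi_1$-injective annulus running from $\partial Z$ to $\partial Z$ or to $R$.

**Lemma 5.** *By isotopy rel $Z$, $\partial$-compression along arcs of $R$, and discarding trivial disks, we can arrange that no piece of $Q$ in $N|\Sigma$ is a trivial disk. No component of $Q$ is replaced by components of larger total index.*

**Proof:** A $\partial$-compression lowers the index by 2 and creates at most one trivial disk, whose removal raises it by 2. An annulus remains an annulus of the same kind.

Use these moves to minimize the number of arcs, and then of circles, of $Q\cap\Sigma$. Since $N\setminus Z$ is irreducible, no circle is trivial in $\Sigma$. Suppose that a piece $D$ is a trivial disk. Then $\partial D$ bounds a disk $E$ in $R(N|\Sigma)$. No circle of $\partial\Sigma$ lies in $E$, so $E$ is cut by arcs of $\partial\Sigma$ lying in $R(N)$.

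Consider an outermost subdisk of $E$. If it lies in $R(N)$, it is a bigon across which we can push $\partial Q$. If it lies in $\Sigma$, it contains a disk along which we can $\partial$-compress $Q$. Either way the number of arcs drops. ∎

Now let $G_1\supset\cdots\supset G_k$ be lean components of $\mathcal G_1,\dots,\mathcal G_k$. Let $c\subset\operatorname{int}G_k$ be a knot which is essential in $M$, and let $X$ be its exterior in $M$. Then $X$ is irreducible.

We define $Z_k\subset Z_{k-1}\subset\cdots\subset Z_1$ in turn. Compress $\partial G_i$ into $G_i$ as far as possible in the complement of $Z_{i+1}$ (of $c$, if $i=k$). Let $Z_i$ be the component containing $c$, with a collar removed. Put $F_i=\partial Z_i$ and $F=\bigcup F_i$. The *layers* are
$$W_0=X\setminus\operatorname{int}Z_1,\qquad W_i=Z_i\setminus\operatorname{int}Z_{i+1},\qquad W_k=Z_k\cap X .$$

An essential curve on $F_i$ is *tame* if an annulus in $G_i\setminus\operatorname{int}Z_i$ joins it to $R(G_i)$. A curve on $F_i$ *separates* if it separates its component.

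**Lemma 6.**

1. *$F_i$ is incompressible in $X$, and $H_1(Z_{i+1};\mathbb Q)\to H_1(Z_i;\mathbb Q)$ is zero.*
2. *If an annulus in $M\setminus\operatorname{int}Z_i$ has essential ends on $F_i$ and is not parallel into $F_i$, its ends are tame.*
3. *If $j<i$, and an annulus in $Z_j\setminus\operatorname{int}Z_i$ joins a tame curve of $F_j$ to a curve of $F_i$, the latter is tame.*
4. *Let $A\subset W_i$ be an annulus with two tame ends on $F_i$, not parallel in $W_i$ into $F_i$. Then $i\ge k-1$, and $c$ is freely homotopic in $G_i$ to a power of an end of $A$.*
5. *Let $a,a'\subset F_i$ be tame, and suppose that $c$ is freely homotopic in $G_i$ to a power of each. If $a$ separates, so does $a'$.*
6. *If annuli in $W_{i-1}$ and $W_i$ join $a\subset F_i$ to $F_{i-1}$ and $F_{i+1}$, then $a$ separates.*

**Proof:** The manifold $G_i\setminus\operatorname{int}Z_i$ is $F_i\times I$ with other pieces attached along disks in the far end. Hence $F_i$ is incompressible in it, $H_1(F_i)$ injects into its homology, and an annulus in it with essential ends on $F_i$ is parallel into $F_i$. Similarly, $H_1(Z_i)$ injects into $H_1(G_i)$, which gives the homological part of (1).

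The manifold $G_i$ is reached from $M$ by taut decompositions, counting those along gates, and by discarding components. Apply Lemma 5 to each decomposition, with $Z=Z_i$. A compressing disk for $F_i$ outside $Z_i$ is never cut, so it ends up in $G_i\setminus\operatorname{int}Z_i$, which is absurd. A compressing disk inside $Z_i\cap X$ can be made disjoint from $F_{i+1}$, by downward induction, contradicting the choice of $Z_i$. This proves (1).

The annulus in (2) has index 0, and at each step its pieces have non-negative index. So a piece adjacent to $F_i$ is either the whole annulus or an annulus running to $R$. The first cannot persist all the way down to $G_i$, and (2) follows. For (3), extend the annulus out to $R(G_j)$ and argue in the same way, starting from $G_j$.

For (4), make the two annuli exhibiting tameness disjoint, by the usual exchanges. They extend $A$ to an annulus in $G_i\setminus c$ with ends in $R$. By (1) these ends are essential in $R$, so the annulus is $\partial$-parallel across a solid torus $V$.

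If $c$ is not in $V$, then neither is $Z_{i+1}$. The incompressible surface $F_i\cap V$ is then an annulus parallel to $A$ in $W_i$, contrary to hypothesis. So $c\subset V$, which gives the homotopy. If $i\le k-2$, then $Z_{i+1}\subset V$ has infinite cyclic group, so the essential loop $c\subset Z_{i+2}$ is non-zero in $H_1(Z_{i+1};\mathbb Q)$. This contradicts (1).

For (5), leanness implies that the characteristic submanifold of $(G_i,R)$ consists of collars of the sutures. By the enclosing theorem [JS], a $\pi_1$-injective singular annulus with boundary in $R$ can be homotoped, as a map of pairs, into $R$ or into that submanifold. So essential loops in $R$ which are homotopic in $G_i$ are homotopic in $\partial G_i$. It follows that non-zero multiples of $a$ and $a'$ are homologous in $G_i\setminus\operatorname{int}Z_i$, and hence in $F_i$.

For (6), the inner annulus and (1) show that $a$ bounds a rational chain in $Z_i$. Together with the outer annulus, this chain is a relative 2-cycle in $Z_{i-1}$. Suppose that a curve $b\subset F_i$ met $a$ once. Pushed slightly out of $Z_i$, it would meet this cycle once. But $b$ is zero in $H_1(Z_{i-1};\mathbb Q)$, by (1). ∎

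We compare $F$ with a Heegaard splitting by means of thin position.

**Theorem** [ST], [Schu, Theorem 1.10 and Lemma 1.11]**:** *Let $X$ be irreducible and let $F\subset X$ be incompressible. The handles of a minimal genus Heegaard splitting of $X$ can be rearranged to give a strongly irreducible generalized Heegaard splitting. Its surfaces, which cut $X$ into compression bodies, can be isotoped to meet $F$ only in curves essential in both.*

**Proposition 7.** *If $X$ has Heegaard genus $h$, then $k=O(h^2)$.*

**Proof:** The theorem gives a family $\mathcal S$ of $O(h)$ closed surfaces of genus at most $h$. The compression bodies between them have $O(h)$ handles in total. We first enlarge $\mathcal S$.

In a non-trivial compression body, consider surfaces $T$ parallel to the positive boundary and meeting $F$ in curves essential in $F$, together with compressing disks $D$ on the inner side of $T$. Minimize the pair $(|D\cap F|,|T\cap F|)$. We claim that $D$ misses $F$.

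Circles of intersection, and arcs inessential in the pieces of $F$, are removed by cutting $D$. Otherwise push $T$ across an outermost subdisk of $D$. This lowers $|D\cap F|$, and it keeps all curves essential unless it turns an annulus of $F$ into a disk. In that case either a copy of this disk compresses the original $T$ and misses $F$, or the annulus is parallel into $T$ and an innermost such annulus can be removed. This proves the claim.

Add to $\mathcal S$ the surface $T$ and a push-off of the non-spherical components of $T$ compressed along $D$. Then repeat inside the latter. After $O(h)$ steps in all, $\mathcal S$ and the disks $D$ cut $X$ into $O(h)$ pieces, each a ball or a product over a closed surface of genus at most $h$. The surface $F$ misses the disks and meets $\mathcal S$ in essential curves. Isotope $F$ to minimize $|F\cap\mathcal S|$ subject to these conditions.

No annulus of $\mathcal S\setminus F$ is now parallel, in its layer, to an annulus of $F$. Such an annulus would miss the disks $D$, so pushing $F$ across it would remove curves and preserve the conditions.

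Since $-\chi(\mathcal S)=O(h^2)$, only $O(h^2)$ pieces of $\mathcal S\setminus F$ are not annuli. The annuli join end to end into $O(h^2)$ *chains*, each an annulus or a torus. An annulus in $W_i$ either joins $F_i$ to $F_{i+1}$, or is an *inward fold* with both ends on $F_i$, or is an *outward fold* with both ends on $F_{i+1}$. The two kinds of fold alternate along a chain.

*Mark* each layer containing a non-annular piece, or containing one of the first two or last two folds of an annular chain. This marks $O(h^2)$ layers.

Suppose that an inward fold has outward folds on both sides of it in its chain. Its ends are tame by Lemma 6(2) and (3). By (4), it lies in $W_{k-1}$ or $W_k$. Call the curves of the chain between such a fold and its two neighboring folds *special*. A special curve on $F_i$ is tame, and $c$ is homotopic in $G_i$ to a power of it.

If there are special curves, let $i_0$ be the least index for which $F_{i_0}$ contains one. For $i_0<i\le k-2$, the part of the chain running inward from that curve crosses $W_{i-1}$ and $W_i$. By (6), it meets $F_i$ in a separating special curve. By (5), every special curve on $F_i$ separates.

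Call $i$ *good* if $2\le i\le k-2$, $i\ne i_0$, and neither $W_{i-1}$ nor $W_i$ is marked. All but $O(h^2)$ indices are good. Let $i$ be good, and let $a$ be a curve of $F_i\cap\mathcal S$. The piece of $\mathcal S$ on the inner side of $a$ is an annulus running to $F_{i+1}$. The piece on the outer side is either an annulus running to $F_{i-1}$ or an outward fold with special ends. In both cases $a$ separates.

So for good $i$ the pieces of each component of $F_i$ form a tree. Choose a leaf $Y_i$ of such a tree. It has positive genus and at most one boundary curve, and it is incompressible in one of our products. By [Wa, Proposition 3.1], it is parallel to an end of that product, or to a subsurface of an end bounded by one curve of $F\cap\mathcal S$. Up to isotopy there are $O(h)$ such subsurfaces in each product, and so $O(h^2)$ altogether.

Finally, suppose that $Y_i$ and $Y_j$, with $i\neq j$, give the same subsurface $Y$. They cobound a region $Y\times I$, which $F$ meets in parallel copies of $Y$ and in $\partial$-parallel annuli. Some two consecutive copies lie in $F_l$ and $F_{l+1}$. Every curve in the first copy is then homotopic in $Z_l$ into $Z_{l+1}$, and so is zero in $H_1(Z_l;\mathbb Q)$. This is impossible for two curves on $\partial Z_l$ which meet once. So there are $O(h^2)$ good indices. ∎

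## §4 The height of the tower

We now combine Proposition 7 with the width estimate. We need one well-known fact about free groups.

**Lemma 8.** *Suppose that a closed edge path in a graph $\Gamma$ represents a non-trivial element of the $m$-th derived subgroup of $\pi_1\Gamma$. Then it crosses some edge at least $2^m$ times.*

**Proof:** Let $\Gamma_j$ be the cover corresponding to the $j$-th derived subgroup. The path lifts to an essential closed path in $\Gamma_m$, whose image contains an embedded cycle. An embedded cycle $\sigma$ in $\Gamma_j$ projects to a null-homologous immersed loop in $\Gamma_{j-1}$. The image therefore contains an embedded cycle, each of whose edges is covered by at least two edges of $\sigma$. Descend $m$ times. ∎

**Proposition 9.** *The tower has height $O(g^2)$.*

**Proof:** Drilling out a curve on a regular level of $f$ adds a bounded number of handles, so the exterior of such a curve has Heegaard genus $O(g)$. By Proposition 7 there is a $k=O(g^2)$ such that no level curve essential in $M$ is isotopic into a lean component $G$ of $\mathcal G_k$.

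By Lemma 2 and Proposition 3, we can position $G$ so that its sutures meet each level in at most $n$ points, where $n=O(C^{k+1}g)$. We may assume that $f|_{\partial G}$ is Morse, with distinct critical values. Regular levels separating these values cut $\partial G$ into planar pieces. The level curves are null-homotopic in $M$, hence in $G$, so they bound disjoint disks in $G$. By irreducibility these disks cut $G$ into balls. Discard the trivial ones.

Thus $G$ is a handlebody, with a complete system of disks each of index at most $n$. Let $\Gamma$ be the dual graph. The class of a loop in $\pi_1G=\pi_1\Gamma$ is the word it spells as it crosses the disks.

Suppose that $G'\subset G$ is a lean component of $\mathcal G_{k+m}$. The groups of the lean components between $G$ and $G'$ are free. Each is rationally, and so integrally, null-homologous in the one before. Hence $\pi_1G'$ lies in the $m$-th derived subgroup of $\pi_1G$.

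Carry the disks down to $G'$ using Lemma 5, labelling each piece by the edge of $\Gamma$ from which it came. The moves do not change the reduced word spelled by a loop. All pieces have non-negative index, so the disks in $G'$ with a given label have total index at most $n$. Those of index 0 are $\partial$-parallel, and we discard them. At most $n/2$ disks with each label remain.

The injection $\pi_1G'\to\pi_1\Gamma$ factors through the dual graph of the remaining disks, and $\pi_1G'\ne1$. So some embedded cycle of this dual graph spells a non-trivial element. It uses each label at most $n/2$ times. By Lemma 8, $2^m\le n/2$, and so $m=O(g^2)$. ∎

Propositions 4 and 9 together give our main result.

**Theorem 10.** *There is a universal constant $C$ with the following property. Let $M$ be a compact, connected, oriented 3-manifold of Heegaard genus $g$, whose interior is hyperbolic of finite volume. Then every admissible surface in $M$ is a union of leaves of a cooriented taut foliation, transverse to $\partial M$, of depth at most $Cg^2$.*

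**Corollary 11.** *Let $K\subset S^3$ be a hyperbolic knot of tunnel number $t$. Every minimal genus Seifert surface $S$ for $K$ is a leaf of a taut foliation of depth at most $C(t+1)^2$. If $\Delta_K\ne1$, or if $S$ is the unique minimal genus Seifert surface, then $S$ can be made the only compact leaf. In these cases $K$ has depth at most $C(t+1)^2$.*

**Proof:** The exterior $M$ has Heegaard genus $t+1$, so the first statement is Theorem 10. In the foliations we build, a compact leaf is non-separating and has coherent longitudinal boundary. It is therefore a Seifert surface, of minimal genus by [Th].

Suppose that $\Delta_K\ne1$. The first rational homology of the infinite cyclic cover is then non-zero, and is carried by a lift of any Seifert surface. Restrict a non-zero cohomology class of this cover to a lift of $M|S$, and scale it. This gives a class $\psi\in H^1(M|S;\mathbb Z)$ which is non-zero on every Seifert surface in $M|S$. Use the restrictions of $\psi$ to pass from $\mathcal G_0$ to $\mathcal G_1$, and alter the start of the proof of Proposition 4 as follows.

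The first horizontal family consists of Seifert surfaces, which cut $M|S$ into slabs with core $\mathcal G_0$. Since $\psi$ is defined on each whole slab, the surface $\Sigma\subset\mathcal G_0$ extends over the slab in the class $\psi$, with no preliminary spins. Spinning it gives the preimage of $0$ under a map from the open slab to $\mathbb R/\mathbb Z$. This map is in the class $\psi$, and increases along the collar fibers.

At each intermediate Seifert surface $S'$, the maps on the two sides restrict to homotopic maps on parallel copies of $S'$. So we can replace them on $S'\times[-\epsilon,\epsilon]$ by a single map increasing along the fibers. The preimage of $0$ is now a surface $L$ which limits only on $S$, and whose complement has the same core as before. Continue the construction from there. The class $\psi$ vanishes on $L$ and on its complement, so $S$ is the only compact leaf.

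Suppose instead that $\Delta_K=1$ and $S$ is unique. Then $K$ is not fibered, so each compact leaf in $M|S$ is parallel to exactly one of $R_+$ and $R_-$. The union of the compact leaves is closed, so on each side there is a farthest one. Delete the two product regions which they cut off, and reglue. ∎

## §5 Concluding remarks

The tunnel number of a knot is less than its bridge number and its braid index, so either of these can replace $t+1$ in Corollary 11. The hyperbolic knots of [Br] all have depth between 2 and one universal constant, however complicated the twisting curve used to build them. Theorem 10 is also uniform over all closed hyperbolic Dehn fillings of a fixed manifold, and over all homology classes in all closed hyperbolic surface bundles of a fixed fiber genus.

Our results have two limitations. For a knot with trivial Alexander polynomial and several minimal genus Seifert surfaces, the foliation may have compact leaves besides $S$. We have also used hyperbolicity, in Section 1 and to rule out torus and annulus leaves, so satellite knots are not covered.

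We have made no attempt to estimate $C$, and we do not claim that the exponent is sharp. The square arises only in Proposition 7, where each of $O(h)$ surfaces is allowed to account for $O(h)$ layers. Nor do we know whether the Heegaard genus is the smallest natural quantity which controls the depth.

**Question.** *Is there a bound on the depth which is linear in the Heegaard genus of $M$, or even in the rank of $\pi_1M$?*
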